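\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\td}{td}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Regular Central Configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Degenerate central configurations are a persistent obstacle in the $n$-body problem: they may split or vanish under perturbation, and Morse theory cannot count them. It is conjectured that for almost all masses there are none. This paper studies the conjecture for the potentials $r^{-a}$, $a>0$. For every number of bodies and in every dimension, we prove it for all transcendental $a$, and in fact for all but finitely many $a$. We also prove a result with no genericity assumption on the masses: for any positive masses, all planar central configurations are non-degenerate except at finitely many exponents. The same is shown for the Riesz energy on the sphere and for the field of positive point charges. The exceptional exponents are not identified, and the Newtonian case $a=1$ is not decided.
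\end{abstract}

\section{Introduction}\label{sec_intro}

Central configurations generate the self-similar motions of the $n$-body problem and describe the limiting shapes of its total collisions. For positive masses $m_1,\ldots,m_n$ and an exponent $a>0$, they are the critical points of
\[
U(x)=\sum_{i<j}m_im_j\,|x_i-x_j|^{-a}
\]
at fixed moment of inertia. Newtonian gravity corresponds to $a=1$.

We call a central configuration \emph{regular} if it is a non-degenerate critical point modulo isometries. A mass vector is \emph{regular in $\R^d$} if all of its central configurations in $\R^d$ are regular. Chazy \cite{chazy} postulated regularity in his work on collisions, but Palmore \cite{palmore} found a degenerate configuration of four bodies. What survives is the conjecture that almost all mass vectors are regular; see \cite{yu} for the statement and \cite{acs} for background.

Little is known about this conjecture. Collinear configurations are always regular, by an argument of Conley (see \cite{pacella}). Moeckel \cite{moeckel85} treated four Newtonian bodies, and Xia \cite{xia} analyzed systems with many small masses. We know of no earlier proof of the conjecture for five or more bodies in the plane, for any $a>0$.

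More is known about the weaker property of finiteness, which is the subject of Smale's sixth problem \cite{smale}. In the planar Newtonian problem it holds for four bodies \cite{hm} and for five bodies with generic masses \cite{ak}. Recent preprints extend the latter result to all positive masses \cite{ct,ll,tomar}. Generic finiteness is also known for configurations of dimension $n-2$ \cite{moeckel01,dias} and for point vortices \cite{xue}. Finiteness does not imply regularity, since an isolated critical point can be degenerate.

The difficulty is a shortage of parameters. If each pair of bodies had its own coupling constant, Sard's theorem would dispose of the planar problem. For $n\ge4$, however, the couplings $m_im_j$ form a null set among all couplings. Swenson, Murray and Kar \cite{smk} faced the same situation with potential games, a null set to which Harsanyi's regularity theorem \cite{harsanyi} does not apply. They wrote the equilibrium condition as a linear system in the payoffs, deduced from sign information that the system keeps full row rank on the smaller class, and counted dimensions. We adapt this idea to prove the following.

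\begin{theorem}\label{thm_main}
Let $n\ge2$.\\
(i) If $a>0$ is transcendental, then almost all mass vectors are regular in every $\R^d$.\\
(ii) The same holds for every $a>0$ outside a finite set of algebraic numbers that depends only on $n$.\\
(iii) There is an integer $C_n$ such that every mass vector is regular in $\R^2$ for all but at most $C_n$ exponents $a>0$.
\end{theorem}

For each $n$, part (ii) covers all sufficiently large integer exponents. It does not tell us whether $a=1$ is exceptional, so it falls short of the Newtonian conjecture.

Part (iii) applies to equal masses and to all other symmetric systems, about which a statement on generic masses says nothing. Its exceptions cannot be removed. Palmore's example is degenerate at $a=1$, and Hampton \cite{hampton} showed that the regular heptagon with equal masses is degenerate at $a=2$.

Regularity is the hypothesis under which central configurations are counted. Thus the upper bound of \cite{nww} for non-degenerate planar configurations becomes a bound for all of them, and Palmore's conditional lower bound \cite{palmore} becomes unconditional.

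\begin{theorem}\label{thm_count}
Let $n\ge3$. For the masses and exponents covered by Theorem~\ref{thm_main}, the number of planar central configurations, up to translations, rotations and dilations, is finite and at least $\frac12(3n-4)(n-1)!$.
\end{theorem}

The method also applies to two problems of electrostatics: the Thomson problem on the sphere, and Maxwell's problem on point charges, where the known bounds \cite{gns} concern non-degenerate equilibria.

\begin{theorem}\label{thm_other}
$~$\\
(i) Let $n\ge3$. For all but finitely many $a>0$, every critical point of the energy $\sum_{i<j}|x_i-x_j|^{-a}$ of $n$ points on $S^2$ is non-degenerate modulo rotations.\\
(ii) Fix distinct points $y_1,\ldots,y_n\in\R^d$ and charges $c_i>0$. For all but finitely many $a>0$, every critical point of $\sum_ic_i|x-y_i|^{-a}$ is non-degenerate.
\end{theorem}

Section~\ref{sec_strategy} sketches the argument, and Section~\ref{sec_notation} fixes notation and states the results we quote. Section~\ref{sec_regular} splits regularity into two conditions and derives Theorem~\ref{thm_count}. Section~\ref{sec_power} contains the rank computation, and Section~\ref{sec_compare} compares it with the one for games. Sections~\ref{sec_exponent} and~\ref{sec_masses} prove Theorem~\ref{thm_main}, Section~\ref{sec_other} proves Theorem~\ref{thm_other}, and Section~\ref{sec_conclusion} records what remains open.

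\subsection{Proof Strategy}\label{sec_strategy}

If Theorem~\ref{thm_main} fails, there is an analytic family of degenerate configurations, parametrized by the masses or by the exponent. The equilibrium equations are linear in the quantities $u_{ij}=|x_i-x_j|^{-a}$, which we treat as independent unknowns. The argument then has three steps.

\begin{enumerate}
\item[(i)] Positivity gives the linear system full rank. This places the family inside a semialgebraic manifold of known dimension (Proposition~\ref{prop_rank}).
\item[(ii)] Ax's transcendence theorem shows that the family satisfies no algebraic relations beyond those of the manifold.
\item[(iii)] Degeneracy would be such an extra relation. When the exponent varies, this is immediate. When the masses vary, it follows by making all but a few of them small (Proposition~\ref{prop_good}).
\end{enumerate}

Several ingredients come from elsewhere. The positivity in step (i) is the mechanism behind Birch's theorem on log-linear models \cite{birch}. Ax's theorem was recently used to exclude curves of critical points of Gaussian mixtures by Wang (see \cite{okuno}), by Okuno \cite{okuno}, and by Am\'endola and Rodriguez \cite{ar}. Its use for transcendental powers is in the spirit of \cite{bkw}. The limit of small masses is a standard device \cite{xia}.

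\section{Notation}\label{sec_notation}

\subsection{Central Configurations}

Write $\R_+=(0,\infty)$ and $\alpha=-a/2<0$. A configuration is a tuple $x\in(\R^d)^n$ of distinct points. Let $E$ be the set of pairs of bodies. For $e=\{i,j\}$ with $i<j$, and a displacement $v\in(\R^d)^n$, put
\[
x_e=x_i-x_j,\quad v_e=v_i-v_j,\quad s_e=|x_e|^2,\quad \ell_e=\log s_e,\quad c_e=m_im_j,
\]
and let $\eta_e(v)=d\ell_e(v)=2\langle x_e,v_e\rangle/s_e$. Products, powers, exponentials and logarithms of vectors in $\R^E$ are taken entrywise.

We have $U=\sum_ec_es_e^\alpha$, and the moment of inertia is a constant multiple of $I=\sum_ec_es_e$. After a unique dilation, a central configuration is a critical point of
\begin{equation}\label{eq_f}
f=I-\alpha^{-1}U,
\end{equation}
and we always use this normalization. With $u=s^\alpha$, the differential and the Hessian of $f$ are
\begin{align}
F(x,u,m)(v)&=\sum_ec_e(s_e-u_e)\,\eta_e(v),\label{eq_F}\\
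H(x,u,m)(v)&=\sum_ec_e\Big[2\Big(1-\frac{u_e}{s_e}\Big)|v_e|^2+(1-\alpha)\,u_e\,\eta_e(v)^2\Big].\label{eq_H}
\end{align}
We use these formulas to define $F$ and $H$ for arbitrary $u\in\R_+^E$.

\begin{definition}
A central configuration $x$ is \emph{regular in $\R^d$} if the kernel of the Hessian of $f$ at $x$ is the tangent space to the orbit of $x$ under the isometries of $\R^d$.
\end{definition}

This is the usual notion. If $x=\rho y$ with $I(y)=1$, then $f=\rho^2-\alpha^{-1}\rho^{2\alpha}U(y)$. At a critical point the mixed second derivatives in $\rho$ and $y$ vanish, and $\partial_\rho^2f=4(1-\alpha)>0$. So $f$ and $U|_{I=1}$ have the same nullity and the same index.

\subsection{Almost All Masses}\label{sec_almost}

A property holds for \emph{almost all} mass vectors if it holds outside a closed subset of $\R_+^n$ of Lebesgue measure zero.

A set is \emph{definable} if it is described by a first-order formula built from real polynomials, inequalities and the exponential function. Centrality and degeneracy are definable conditions on $(x,m,a)$. We use the following consequences of o-minimality \cite{wilkie,vdd} and of analytic cell decomposition \cite{vddm}.

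\begin{enumerate}
\item[(D1)] A definable set has finitely many connected components. If a definable subset of $\R^\nu$ has empty interior, then its closure has measure zero, and for $\nu=1$ it is finite.
\item[(D2)] In a definable family of finite sets, the cardinalities are bounded.
\item[(D3)] If the projection of a definable set $Z\subset\R^\nu\times\R^q$ to $\R^\nu$ has interior points, then $Z$ contains the graph of an analytic map on an open ball.
\end{enumerate}

\subsection{Transcendence Degree}\label{sec_td}

Given an open ball $O$, let $\M$ be the fraction field of the ring of real analytic functions on $O$. For tuples of elements of $\M$, let $\td(\cdot)$ denote the transcendence degree over $\R$ of the field they generate. It does not change when $O$ is shrunk.

\begin{theorem}[Ax {\cite[Theorem 3]{ax}}]\label{thm_ax}
Let $h_1,\ldots,h_r$ be analytic on $O$ and linearly independent over $\Q$ modulo constants. Let $\rho$ be the rank over $\M$ of their Jacobian matrix. Then
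\[
\td(h_1,\ldots,h_r,e^{h_1},\ldots,e^{h_r})\ge r+\rho.
\]
\end{theorem}

A \emph{Nash manifold} is a semialgebraic analytic submanifold of a Euclidean space. We need three standard facts \cite{bcr}. A Nash manifold has the same dimension as its Zariski closure. If it is connected, that closure is irreducible. Finally, the nonsingular points of an irreducible real algebraic set form a Nash manifold, whose complement is a proper algebraic subset.

\section{Regular Configurations and Their Affine Hulls}\label{sec_regular}

Suppose that the affine hull of $x$ has dimension $p$, so that $1\le p\le n-1$. Let $G_p$ be the space of $v\in(\R^p)^n$ with $v_i\in\R^{i-1}\times\{0\}$ for $i=1,\ldots,p$. It has codimension $p(p+1)/2$. Let $X_p\subset G_p$ be the open set of configurations in which $x_1,\ldots,x_{p+1}$ are affinely independent. After relabeling the bodies and applying an isometry, we may assume that $x\in X_p$. Put $J=\{p+2,\ldots,n\}$.

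\subsection{Tangential Degeneracy}

A central configuration $x\in X_p$ is \emph{tangentially degenerate} if $H(x,s^\alpha,m)$ is singular on $G_p$. Equivalently, $x$ is a degenerate critical point of $f|_{X_p}$.

\begin{lemma}\label{lem_inj}
At every $x\in X_p$, the map $\eta:G_p\to\R^E$ is injective.
\end{lemma}

\begin{proof}
Let $\eta(v)=0$. We have $v_1=0$. Suppose that $v_1=\cdots=v_{j-1}=0$. Then $v_j$ is orthogonal to the vectors $x_j-x_i$, $i<j$. These span $\R^{\min(j-1,p)}\times\{0\}$, which contains $v_j$. Hence $v_j=0$.
\end{proof}

\subsection{Normal Degeneracy}

For $z\in\R^n$, define
\[
Q(x,u,m)(z)=\sum_{i<j}m_im_j\Big(1-\frac{u_{ij}}{s_{ij}}\Big)(z_i-z_j)^2.
\]
A central configuration $x\in X_p$ is \emph{normally degenerate} if $Q(x,s^\alpha,m)$ is singular on $\R^J=\{z:z_1=\cdots=z_{p+1}=0\}$. Both kinds of degeneracy are detected by the product
\begin{equation}\label{eq_D}
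D(x,u,m)=\det\big(H|_{G_p}\big)\,\det\big(Q|_{\R^J}\big),
\end{equation}
in which an empty determinant equals $1$.

\subsection{Regularity and the Two Degeneracy Conditions}

\begin{lemma}\label{lem_split}
A central configuration $x\in X_p$ is regular in $\R^p$ if and only if it is not tangentially degenerate. For $d>p$, it is regular in $\R^d$ if and only if it is neither tangentially nor normally degenerate.
\end{lemma}

\begin{proof}
By \eqref{eq_H}, the Hessian is the direct sum of its restriction to $(\R^p)^n$ and $d-p$ copies of $2Q$. The tangent space to the orbit lies in the kernel and splits in the same way.

Its part in $(\R^p)^n$ has dimension $p(p+1)/2$ and is annihilated by $\eta$. By Lemma~\ref{lem_inj}, it is a complement of $G_p$. Its part in each copy of $\R^n$ consists of the vectors $(h(x_i))_i$ with $h$ affine, and these form a complement of $\R^J$. The lemma follows.
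\end{proof}

The next proof is Conley's argument, written for a general exponent.

\begin{lemma}\label{lem_collinear}
A collinear central configuration is regular in $\R^2$ and has index $n-2$.
\end{lemma}

\begin{proof}
Label the bodies so that $x_1<\cdots<x_n$, and put $g_e=s_e^{\alpha-1}$. Along the line the Hessian is $\sum_ec_e[2+(2-4\alpha)g_e]v_e^2$, which is positive definite modulo translations.

In the mass inner product, $Q$ is represented by the self-adjoint operator $(Nz)_i=\sum_{j\ne i}m_j(1-g_{ij})(z_i-z_j)$. It annihilates the constants, and $Nx=0$ by centrality. If $z$ is nondecreasing and nonconstant with $z_k=z_{k+1}$, then
\[
(Nz)_{k+1}-(Nz)_k=\sum_{j\ne k,k+1}m_j(g_{kj}-g_{k+1,j})(z_k-z_j)>0,
\]
because $g$ decreases strictly with distance. So, in the coordinates $z_{k+1}-z_k$ on $\R^n$ modulo constants, $N$ has positive off-diagonal entries. Since $x$ has positive coordinates, the Perron--Frobenius theorem shows that $0$ is a simple eigenvalue and that the other $n-2$ eigenvalues are negative.
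\end{proof}

We can now deduce Theorem~\ref{thm_count} from Theorem~\ref{thm_main} by Palmore's count. For a regular mass vector, $U$ is a proper positive Morse function on the space of planar shapes. By (D1), it has finitely many critical points.

The shape space has Poincar\'e polynomial $\prod_{j=2}^{n-1}(1+jt)$ \cite{arnold}. Its Betti numbers add up to $n!/2$, and the one in degree $n-2$ is $(n-1)!$. The Morse polynomial exceeds the Poincar\'e polynomial by $(1+t)R(t)$, where $R$ has nonnegative coefficients. Modulo translations, $f$ is proper and strictly convex on each ordering of the line, so there are $n!/2$ collinear critical points. They have index $n-2$, whence $R(1)\ge n!/2-(n-1)!$. The total number of critical points is $n!/2+2R(1)\ge\frac12(3n-4)(n-1)!$.

\section{Degeneracy in Sums of Powers}\label{sec_power}

In this section and in Section~\ref{sec_exponent} we work in a more general setting.

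Let $X\subset\R^q$ be open and semialgebraic, and let $E$ be a finite set. Let $s_e$, $e\in E$, be rational functions that are positive on $X$ and whose denominators do not vanish there. Put $\ell=\log s$, and assume that $d\ell:\R^q\to\R^E$ is injective at every point of $X$.

Let $m\in\R_+^\nu$ be a parameter; the case $\nu=0$ means that the coefficients are fixed. Let $P(x,m)$ and $c_e(m)$ be polynomials, with $c_e>0$ on $\R_+^\nu$. For $\alpha<0$, consider
\[
f=P-\alpha^{-1}\sum_ec_es_e^\alpha.
\]
By Lemma~\ref{lem_inj}, the restriction of \eqref{eq_f} to $X_p$ is of this form.

\subsection{Degenerate Exponents}

\begin{proposition}\label{prop_exponent}
Let $\nu=0$. Then $f$ has a degenerate critical point in $X$ for only finitely many $\alpha<0$.
\end{proposition}

\subsection{Roadmap of Proof of Proposition~\ref{prop_exponent}}

Along an analytic branch $x(\alpha)$ of critical points, let $u=s^\alpha$, and let $k$ be the dimension of the $\Q$-span of the functions $\ell_e$. The rank computation below gives $\td(x,u)\le k$. Ax's theorem gives $\td(\alpha,x,u)\ge k+1$. Hence the function $\alpha$ is transcendental over $\R(x,u)$. Degeneracy along the branch would make it algebraic.

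\subsection{Analysis of Degeneracy: Setup}

Let $A(x,m)$ be the matrix with columns $c_e\,d\ell_e$. For $u\in\R_+^E$, define
\[
F=d_xP-A(x,m)u,\qquad
B=d_x^2P-\sum_ec_eu_e\,d^2\ell_e,\qquad
S=\sum_ec_eu_e\,(d\ell_e)^2.
\]
When $u=s^\alpha$, the differential of $f$ is $F$ and its Hessian is $B-\alpha S$. This agrees with \eqref{eq_F} and \eqref{eq_H}. The entries of $F$, $B$ and $S$ are rational in $(x,u,m)$ and do not involve $\alpha$. The form $S$ is positive definite.

A family of critical points may obey many algebraic relations among the $x$'s and many multiplicative relations among the $u$'s. The next proposition says that $A$ keeps full row rank after all of these are imposed.

\begin{proposition}\label{prop_rank}
Let $t\mapsto(x(t),u(t),m(t))\in X\times\R_+^E\times\R_+^\nu$ be analytic on a ball $O$ and satisfy $F=0$. Let $L\subset\R^E$ be a $k$-dimensional subspace, defined over $\Q$, such that $\ell(x(t))$ and $\log u(t)$ are constant modulo $L$. Then there are $t_0\in O$ and a Nash manifold $Y\subset X$, containing $x(t)$ for $t$ near $t_0$, with the following properties.\\
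(i) $d\ell(T_xY)\subset L$ for all $x\in Y$.\\
(ii) The set
\[
V=\big\{(x,u,m)\in Y\times\R_+^E\times\R_+^\nu:\ \log u-\log u(t_0)\in L,\ \ F(x,u,m)|_{T_xY}=0\big\}
\]
is a Nash manifold of dimension $k+\nu$.

In particular, $\td(x,u,m)\le k+\nu$.
\end{proposition}

\begin{proof}
The Zariski closure $Z$ of $x(O)$ is irreducible, because the analytic functions on $O$ form a domain. Let $Y$ be the set of nonsingular points of $Z$ that lie in $X$. Since $x(O)$ is Zariski dense in $Z$, some $x(t_0)$ lies in $Y$, and then so do the nearby $x(t)$.

If $b$ is an integer vector orthogonal to $L$, the rational function $\prod_es_e^{b_e}$ is constant on $x(O)$, and hence on $Y$. Such vectors span $L^\perp$, which proves (i).

The set $\mathcal T=u(t_0)\exp(L)$ is cut out of $\R_+^E$ by binomial equations, so it is a Nash manifold of dimension $k$. The semialgebraic set $V$ is locally defined in $Y\times\mathcal T\times\R_+^\nu$ by $\dim Y$ analytic equations. We check that their differentials are independent.

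Fix $(x,u,m)\in V$ and $w\in T_xY$. By (i), the curve $\varepsilon\mapsto u\exp(\varepsilon\,d\ell(w))$ stays in $\mathcal T$. For $v\in T_xY$, the derivative of $F(v)$ along this curve at $\varepsilon=0$ is
\begin{equation}\label{eq_rank}
-\sum_ec_eu_e\,d\ell_e(w)\,d\ell_e(v)=-S(w,v).
\end{equation}
Since $S$ is definite on $T_xY$, every linear form on $T_xY$ arises from some $w$. Thus $V$ is a manifold of dimension $(\dim Y+k+\nu)-\dim Y$, which proves (ii).

The last assertion holds because $V$ contains the family for $t$ near $t_0$.
\end{proof}

\section{Potential Games: Discussion and Proof Techniques}\label{sec_compare}

Nothing later depends on this section.

In \cite{smk}, an equilibrium $x$ of a game with common payoff vector $u$ satisfies $A(x)u=0$. The sign pattern of $A(x)$ forces full row rank. The pairs $(x,u)$ therefore form a manifold of the same dimension as the space of payoffs, and Sard's theorem applies to its projection.

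A literal translation, with masses in place of payoffs, fails. The planar problem has $2n-3$ equations and only $n$ masses, so full row rank in the masses is impossible for $n\ge4$.

In Proposition~\ref{prop_rank}, the role of the payoffs is played by the pair energies $u_e$, and the role of the sign pattern by \eqref{eq_rank}. Again $V$ has the dimension of the coefficient space, here $\mathcal T\times\R_+^\nu$. The new difficulty is that $u$ cannot be chosen freely, since $u=s^\alpha$. Ax's theorem will show that polynomial equations cannot detect this constraint.

\section{Proof of Proposition~\ref{prop_exponent}}\label{sec_exponent}

Suppose that infinitely many exponents admit a degenerate critical point. By (D1) and (D3), there is an analytic branch $x(\alpha)$ of degenerate critical points over an interval. We regard $\alpha$, $x$, $\ell$, $s$ and $u=\exp(\alpha\ell)$ as functions on this interval.

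Let $\Lambda\subset\M$ be the $\Q$-span of the $\ell_e$, and let $k=\dim_\Q\Lambda$. Let $L\subset\R^E$ be the orthogonal complement of the rational vectors $b$ with $\sum_eb_e\ell_e=0$. Then $\dim L=k$, and both $\ell$ and $\log u$ take values in $L$. Proposition~\ref{prop_rank} gives
\begin{equation}\label{eq_upper}
\td(x,u)\le k.
\end{equation}

\begin{lemma}\label{lem_lower1}
We have $\td(\alpha,x,u)\ge k+1$.
\end{lemma}

\begin{proof}
This is clear if $k=0$, so let $k\ge1$. Let $K=\R(\alpha)\subset\M$ be the field of rational functions. Put $\Lambda_0=\Lambda\cap K$ and $k_0=\dim_\Q\Lambda_0$. Let $k'$ be the dimension of the $K$-span of the image of $\Lambda$ in $\M/K$. We claim that the image $W$ of $\Lambda+\alpha\Lambda$ in $\M/\R$ satisfies
\begin{equation}\label{eq_W}
\dim_\Q W\ge k+k'.
\end{equation}

By Lemma~\ref{lem_linear} in Appendix~\ref{app_aux}, the image of $W$ in $\M/K$ has dimension at least $(k-k_0)+k'$. To bound the kernel of $W\to\M/K$, write $\Lambda_0=\Lambda^-\oplus\Lambda^+$, where $\Lambda^-$ consists of the elements that vanish at infinity. Suppose that $h^-+\alpha h^+$ is constant, with $h^\pm\in\Lambda^\pm$. Then $h^+$ vanishes at infinity, so $h^+=0$, and then $h^-=0$. Hence the kernel has dimension at least $k_0$, and \eqref{eq_W} follows.

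Choose a basis of $W$ from among the functions $\ell_e$ and $\alpha\ell_e$. Theorem~\ref{thm_ax} gives $\td(\ell,\alpha\ell,s,u)\ge k+k'+1$. Every $\ell_e$ is a $K$-linear combination of $1$ and a fixed set of $k'$ of the $\ell_e$'s. Therefore $\td(\ell,\alpha\ell,s,u)\le\td(\alpha,x,u)+k'$, which proves the lemma.
\end{proof}

By \eqref{eq_upper} and Lemma~\ref{lem_lower1}, $\alpha$ is transcendental over $\R(x,u)$. On the other hand, the branch is degenerate, so
\[
\det\big(B(x,u)-\alpha S(x,u)\big)=0.
\]
This is a polynomial equation for $\alpha$ over $\R(x,u)$, with leading coefficient $\pm\det S\ne0$. The contradiction proves Proposition~\ref{prop_exponent}.\qed

\begin{proof}[Proof of Theorem~\ref{thm_main}(iii)]
Fix $m$, and apply Proposition~\ref{prop_exponent} to $f|_{X_p}$ for each $p$ and each labeling of the bodies. Only finitely many exponents admit a tangentially degenerate central configuration. By (D2), their number is bounded independently of $m$.

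For all other exponents, Lemma~\ref{lem_split} shows that every central configuration, of any dimension, is regular within its affine hull. In the plane this leaves only the collinear configurations, which are covered by Lemma~\ref{lem_collinear}.
\end{proof}

\section{Degenerate Mass Vectors}\label{sec_masses}

We return to the function \eqref{eq_f}. The exponent is now a fixed number, and the masses vary. Let $\Sigma_p(a)$ be the set of $m\in\R_+^n$ that have a central configuration $x\in X_p$ with $D(x,s^\alpha,m)=0$.

\begin{proposition}\label{prop_masses}
If $a>0$ is transcendental, then $\Sigma_p(a)$ has empty interior.
\end{proposition}

The proof uses an auxiliary problem in which the configuration is frozen. Fix $x^0\in X_p$, evaluate $s$ and $\eta$ at $x^0$, and put $u^0=s^\alpha$. For $m\in\R_+^n$ and $w\in G_p$, let
\begin{equation}\label{eq_Psi}
\Psi_m(w)=\sum_ec_e\Big(u^0_e\exp(\eta_e(w))-s_e\,\eta_e(w)\Big).
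\end{equation}
By Lemma~\ref{lem_inj}, $\Psi_m$ has positive definite Hessian and tends to $+\infty$ at infinity. Moreover,
\begin{equation}\label{eq_dPsi}
d\Psi_m(w)=-F\big(x^0,\,u^0\exp(\eta(w)),\,m\big).
\end{equation}
Let $w(m)$ be the unique critical point of $\Psi_m$ on $G_p$, and put $\hat u(m)=u^0\exp(\eta(w(m)))$.

\begin{proposition}\label{prop_good}
For every $x^0\in X_p$ there is $m\in\R_+^n$ with $D(x^0,\hat u(m),m)\ne0$.
\end{proposition}

This is proved in Appendix~\ref{app_good}.

\begin{proof}[Proof of Proposition~\ref{prop_masses}]
Suppose otherwise. By (D3), there is an analytic family $x(m)\in X_p$ over a ball $O\subset\R_+^n$ along which $F=0$ and $D=0$, with $u=s^\alpha$.

Let $\Lambda$ be the $\Q$-span of the $\ell_e$ in $\M/\R$. Put $k=\dim_\Q\Lambda$ and $k'=\dim_\R\R\Lambda$. Let $L$ be the orthogonal complement of the rational vectors $b$ for which $\sum_eb_e\ell_e$ is constant. Then $\dim L=k$, and $\ell$ and $\log u=\alpha\ell$ are constant modulo $L$.

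Apply Proposition~\ref{prop_rank} with $t=m$ and $\nu=n$. It provides $Y$, $V$ and a base point $(x^0,u^0,m^0)$ of the family. Let $V^0$ be the connected component of $V$ through the base point. After shrinking $O$, the family lies in $V^0$.

\smallskip
\emph{Step 1: $\td(x,u,m)\ge k+n$.} Let $\rho$ be the rank of the Jacobian matrix of $\ell$ with respect to $m$. Since $\alpha$ is transcendental, Lemma~\ref{lem_linear} gives $\dim_\Q(\Lambda+\alpha\Lambda)\ge k+k'$. By Theorem~\ref{thm_ax}, $\td(\ell,s,u)\ge k+k'+\rho$. As $\td(\ell)\le k'$, it follows that $\td(s,u)\ge k+\rho$.

The gradients of the $s_e$ and $u_e$ span a subspace of $\M^n$ of dimension $\rho$. Choose $n-\rho$ of the coordinates $m_i$ whose gradients span a complement. A function that is algebraic over some other functions has its gradient in the span of theirs. So the chosen coordinates are algebraically independent over $\R(s,u)$, which proves the claim.

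\smallskip
\emph{Step 2: $F$ and $D$ vanish on $V^0$.} The Zariski closure of $V^0$ is irreducible of dimension $k+n$. It contains the Zariski closure of the family, whose dimension is at least $k+n$ by Step 1. The two closures therefore coincide.

Now $D$ and the components of $F$ are polynomials in $(x,u,m)$ divided by products of the $s_e$. They vanish on the family, so they vanish on $V^0$. Here $F$ vanishes as a linear form on all of $G_p$, although the definition of $V$ asks for this only on $T_xY$.

\smallskip
\emph{Step 3: $(x^0,\hat u(m),m)\in V^0$ for all $m\in\R_+^n$.} Let $\tilde w(m)$ be the minimizer of $\Psi_m$ on the subspace $T_{x^0}Y$. It depends continuously on $m$ by the implicit function theorem, and $\tilde w(m^0)=0$. By \eqref{eq_dPsi} and Proposition~\ref{prop_rank}(i), the point
\[
\big(x^0,\ u^0\exp(\eta(\tilde w(m))),\ m\big)
\]
lies in $V$. Since $\R_+^n$ is connected, it lies in $V^0$. By Step 2 and \eqref{eq_dPsi}, $\tilde w(m)$ is then a critical point of $\Psi_m$ on all of $G_p$. Thus $\tilde w(m)=w(m)$, as required.

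\smallskip
Steps 2 and 3 give $D(x^0,\hat u(m),m)=0$ for every $m\in\R_+^n$. This contradicts Proposition~\ref{prop_good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}(i) and (ii)]
By Lemma~\ref{lem_split}, a mass vector that is irregular in some $\R^d$ belongs, after a permutation, to one of $\Sigma_1(a),\ldots,\Sigma_{n-1}(a)$. If all of these sets have empty interior, then almost all mass vectors are regular by (D1). So Proposition~\ref{prop_masses} gives (i).

The set of $a>0$ for which some $\Sigma_p(a)$ has interior points is definable. It consists of algebraic numbers, so it contains no interval. By (D1) it is finite, which gives (ii).
\end{proof}

\section{Regularity on the Sphere and for Point Charges}\label{sec_other}

Both parts of Theorem~\ref{thm_other} use Proposition~\ref{prop_exponent} with $P=0$.

\begin{proof}[Proof of Theorem~\ref{thm_other}(i)]
Suppose first that the points do not lie on a great circle. Relabel them so that $x_1,x_2,x_3$ are linearly independent. Rotate $x_1$ to the north pole and $x_2$ onto a fixed meridian. Stereographic projection from $x_1$ identifies this slice with an open semialgebraic subset of $\R^{2n-3}$, on which the $s_{ij}=2-2\langle x_i,x_j\rangle$ are rational.

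Let $v$ be tangent to the slice with $d\ell(v)=0$. Then $v_1=0$. The vector $v_2$ lies in the span of $x_1,x_2$ and is orthogonal to both, so it vanishes. Next $v_3$, and then every other $v_j$, is orthogonal to $x_1,x_2,x_3$. Hence $v=0$, and Proposition~\ref{prop_exponent} applies.

Now suppose that the points lie on the equator. By reflection symmetry, the Hessian splits into a horizontal and a vertical part. The function $(2\sin(\theta/2))^{-a}$ has positive second derivative on $(0,2\pi)$. So the horizontal part is positive definite modulo rotation, and the regular polygon is the only critical point with a given cyclic order.

Lifting the points to heights $h_i$ changes $s_{ij}$ by $(h_i^2+h_j^2)\cos\theta_{ij}-2h_ih_j+O(|h|^4)$, where $\theta_{ij}$ is the difference of longitudes. The vertical part is thus circulant, with eigenvalues
\[
2\alpha\sum_{j=1}^{n-1}\Big(2\sin\frac{\pi j}{n}\Big)^{-a-2}\Big(\cos\frac{2\pi j}{n}-\cos\frac{2\pi jk}{n}\Big),\qquad k=0,\ldots,n-1.
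\]
The values $k=1$ and $k=n-1$ give the two zero eigenvalues that come from rotations. For any other $k$, the terms $j=1$ and $j=n-1$ are equal and nonzero, and they dominate as $a\to\infty$. The eigenvalue is then a nonzero multiple of a nontrivial real exponential sum in $a$, so it has finitely many zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_other}(ii)]
Put $s_i=|x-y_i|^2$. A critical point is a weighted average of the $y_i$, so it lies in their affine hull $\Pi$. At such a point the Hessian splits along $\Pi$ and its orthogonal complement. On the complement it is $2\alpha\sum_ic_is_i^{\alpha-1}$ times the identity, which is nonsingular. On $X=\Pi\setminus\{y_1,\ldots,y_n\}$, the vectors $x-y_i$ span the tangent space. Hence $d\ell$ is injective, and Proposition~\ref{prop_exponent} applies.
\end{proof}

\section{Conclusion}\label{sec_conclusion}

For every number of bodies, the conjecture that almost all masses are regular holds in all dimensions for all but finitely many power laws. In the plane, each individual mass vector is regular for all but boundedly many power laws. Both results rest on the rank computation \eqref{eq_rank}.

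Two questions remain. The first is whether the finite set in Theorem~\ref{thm_main}(ii) contains $a=1$. At a fixed rational exponent, $u$ is algebraic over $x$, so Step 1 of Section~\ref{sec_masses} breaks down. The second is whether Theorem~\ref{thm_main}(iii) holds in $\R^3$. By Section~\ref{sec_exponent}, only the normal degeneracy of planar configurations is left to be excluded.

\appendix

\section{Proof of Proposition~\ref{prop_good}}\label{app_good}

We write $x$ for $x^0$. Call the bodies $1,\ldots,p+1$ \emph{heavy} and those in $J$ \emph{light}. We take $m=(b,\varepsilon,\ldots,\varepsilon)$ with $b\in\R_+^{p+1}$. Step 1 describes the limit $\varepsilon=0$, Steps 2 and 3 show that it is non-degenerate for a suitable $b$, and Step 4 passes to small $\varepsilon>0$.

\smallskip
\emph{Step 1: The limit problem.} Write $G_p=G'\times(\R^p)^J$, where $G'$ holds the heavy components. The induction in Lemma~\ref{lem_inj} shows that the forms $\eta_e$ of the heavy pairs have no common kernel in $G'$. There are $p(p+1)/2=\dim G'$ of them. So there is a unique $w'\in G'$ with $u_e^0\exp(\eta_e(w'))=s_e$ for all heavy pairs. It does not depend on $b$.

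In what follows, $j$ is light and sums over $i$ run over the heavy bodies. With the heavy components fixed at $w'$, let $w_j(b)\in\R^p$ minimize
\begin{equation}\label{eq_light}
\sum_ib_i\Big(u^0_{ij}\exp(\eta_{ij}(w))-s_{ij}\,\eta_{ij}(w)\Big).
\end{equation}
The vectors $x_j-x_i$ span $\R^p$, so the minimizer is unique, non-degenerate and analytic in $b$. Let $\gamma_{ij}$ be the value of $u^0_{ij}\exp(\eta_{ij}(w))/s_{ij}$ at the minimizer. Stationarity means that
\begin{equation}\label{eq_balance}
\sum_ib_i(1-\gamma_{ij})(x_j-x_i)=0.
\end{equation}
Define a number $\tau_j$ and a quadratic form $H_j$ on $\R^p$ by
\[
\tau_j=\sum_ib_i(1-\gamma_{ij}),\qquad
H_j(v)=2\tau_j|v|^2+4(1-\alpha)\sum_i\frac{b_i\gamma_{ij}}{s_{ij}}\langle x_j-x_i,v\rangle^2.
\]

\emph{Step 2: $\tau_j\ne0$ for every $b$.} If $\tau_j=0$, then \eqref{eq_balance} is an affine dependence among the heavy bodies, so $\gamma_{ij}=1$ for all heavy $i$. Let $C$ consist of $j$ and the heavy bodies. For every pair $e$ in $C$ we then have $u_e^0\exp(\eta_e(w))=s_e$. Since $u^0=s^\alpha$, this says that
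\begin{equation}\label{eq_slogs}
2\langle x_e,w_e\rangle=(1-\alpha)\,s_e\log s_e.
\end{equation}
The $p+2$ points of $C$ lie in $\R^p$, so there is a nonzero $\lambda\in\R^C$ with $\sum_k\lambda_k=0$ and $\sum_k\lambda_kx_k=0$. These two relations give
\[
\sum_{k,l\in C}\lambda_k\lambda_l\langle x_k-x_l,w_k-w_l\rangle=0.
\]
By \eqref{eq_slogs}, $\sum_{k\ne l}\lambda_k\lambda_l\,s_{kl}\log s_{kl}=0$. This contradicts Lemma~\ref{lem_spline}.

\smallskip
\emph{Step 3: For some $b$, all the $H_j$ are nonsingular.} Fix $j$, and choose a heavy index $i_0$ such that the vectors $x_j-x_i$, $i\ne i_0$, form a basis of $\R^p$. Keep the other $b_i$ fixed and let $b_{i_0}\to0$.

At $b_{i_0}=0$, the function \eqref{eq_light} still has positive definite Hessian. Its critical point is given by the $p$ conditions $\gamma_{ij}=1$, $i\ne i_0$, which are independent linear equations for $w_j$. By the implicit function theorem, $w_j(b)$ converges to this point. Hence $\tau_j\to0$, and $H_j$ tends to a positive definite form.

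Thus $\det H_j$ is an analytic function on $\R_+^{p+1}$ that does not vanish identically. The same is then true of $\prod_{j\in J}\det H_j$. Fix $b$ at which this product is nonzero.

\smallskip
\emph{Step 4: Small positive masses.} In the system $d\Psi_m=0$, divide the equations of the light components by $\varepsilon$. The resulting system is analytic in $(w,\varepsilon)$, including at $\varepsilon=0$. There it has the solution $(w',(w_j(b))_{j\in J})$, and its Jacobian is block triangular with positive definite diagonal blocks. By the implicit function theorem and the uniqueness of $w(m)$, the point $w(m)$ converges to this solution as $\varepsilon\to0$. So $\hat u_e/s_e$ tends to $1$ on heavy pairs, tends to $\gamma_{ij}$ on mixed pairs, and stays bounded on light pairs.

Now divide the light rows of the matrix of $H(x,\hat u(m),m)|_{G_p}$ by $\varepsilon$. By \eqref{eq_H}, the result converges to a block triangular matrix. Its diagonal blocks are the $H_j$ and the form $(1-\alpha)\sum_{e\text{ heavy}}c_es_e\eta_e^2$, which is positive definite on $G'$. Likewise, $\varepsilon^{-1}Q(x,\hat u(m),m)|_{\R^J}$ converges to the diagonal matrix with entries $\tau_j$. Both limits are nonsingular, so the product \eqref{eq_D} is nonzero for small $\varepsilon>0$.\qed

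\section{Auxiliary Lemmas}\label{app_aux}

\begin{lemma}\label{lem_linear}
Let $K$ be a field of characteristic zero, and let $\alpha\in K$ be transcendental over $\Q$. If $\Lambda$ is a finite-dimensional $\Q$-subspace of a $K$-vector space, then
\[
\dim_\Q(\Lambda+\alpha\Lambda)\ge\dim_\Q\Lambda+\dim_KK\Lambda.
\]
\end{lemma}

\begin{proof}
Let $h=(h_1,\ldots,h_k)^T$ be a basis of $\Lambda$, and let $r=\dim_\Q(\Lambda\cap\alpha\Lambda)$. A basis of the intersection gives rational $r\times k$ matrices $M_0,M_1$ of rank $r$ with $M_0h=\alpha M_1h$. Some $r\times r$ minor of $M_0-TM_1$ is a polynomial of degree $r$ in $\Q[T]$, and so does not vanish at $T=\alpha$. Hence the $h_i$ satisfy $r$ independent relations over $K$, and $\dim_KK\Lambda\le k-r$. Since $\dim_\Q(\Lambda+\alpha\Lambda)=2k-r$, the lemma follows.
\end{proof}

The last lemma is the conditional positive definiteness of the thin-plate spline kernel; see Micchelli \cite{micchelli}.

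\begin{lemma}\label{lem_spline}
Let $x_k$ be finitely many distinct points of $\R^p$, and put $s_{kl}=|x_k-x_l|^2$. If $\lambda\ne0$ satisfies $\sum_k\lambda_k=0$ and $\sum_k\lambda_kx_k=0$, then $\sum_{k\ne l}\lambda_k\lambda_l\,s_{kl}\log s_{kl}>0$.
\end{lemma}

\begin{proof}
For $s\ge0$, with $0\log0=0$, we have
\[
s\log s=\int_0^\infty\big(e^{-ts}-1+s(1-e^{-t})\big)\,\frac{dt}{t^2}.
\]
Indeed, both sides are continuous, vanish at $0$ and $1$, and have second derivative $1/s$ for $s>0$. The hypotheses give $\sum_{k,l}\lambda_k\lambda_l=0$ and $\sum_{k,l}\lambda_k\lambda_ls_{kl}=0$. The sum in question therefore equals
\[
\int_0^\infty\sum_{k,l}\lambda_k\lambda_l\,e^{-ts_{kl}}\,\frac{dt}{t^2}.
\]
The integrand is positive, because the Gaussian has a positive Fourier transform.
\end{proof}

\end{document}
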